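# A proof of Holt's conjectures on the cohomology of locally finite groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a locally finite group of cardinality $\aleph_n$. We prove in ZFC that $G$ has rational cohomological dimension $n+1$. We also prove that its cohomology with induced coefficients is concentrated in degree $n+1$, where it has the largest possible cardinality. This settles three conjectures made by Holt in 1981. The lower bound on the dimension extends to all amenable groups.

## 1. Introduction

For an abelian group $A$ and a set $Y$, let $AY$ be the group of finitely supported functions $Y\to A$. A group $G$ acts on $AG$ by left translation. Throughout, $m$ and $n$ are non-negative integers.

Let $G$ be locally finite of cardinality $\aleph_n$, and let $k$ be a finite field whose characteristic is not the order of an element of $G$. Holt [H1, H2, H3] conjectured the following; see [KT] for this formulation.

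1. $\operatorname{cd}_kG=n+1$.
2. $|H^{n+1}(G;kG)|=2^{\aleph_n}$.
3. $H^q(G;kG)=0$ for $q\le n$.

Dicks, Kropholler, Leary and Thomas extended these conjectures to arbitrary coefficients [DKLT, Conjectures 1.2, 1.6, 1.7]. We prove them all.

**Theorem A.** *Let $G$ be locally finite and let $A$ be an abelian group.*

*(a) If $|G|\ge\aleph_n$, then $H^q(G;AG)=0$ for $q\le n$.*

*(b) If $|G|=\aleph_n$, then $H^{n+1}(G;AG)$ contains a copy of the product $A^{\aleph_n}$ and has cardinality $|A|^{\aleph_n}$.*

**Theorem B.** *Let $G$ be locally finite, and let $R$ be a nonzero ring in which the orders of all elements of $G$ are invertible. Then $\operatorname{cd}_RG=n+1$ if $|G|=\aleph_n$, and $\operatorname{cd}_RG=\infty$ if $|G|\ge\aleph_\omega$.*

**Theorem C.** *If $G$ is amenable and $|G|\ge\aleph_n$, then $\operatorname{cd}_kG\ge n+1$ for every field $k$.*

As a consequence, the Kropholler–Mislin conjecture on classifying spaces for proper actions holds for all elementary amenable groups (Corollary 10).

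**Previous results.** To my knowledge, the best earlier results are those collected in [DKLT, §1].

- All three conjectures were known for $n\le1$, by [H3] and [DKLT]. The case $q=1$ of (3) is Holt's theorem that uncountable locally finite groups have one end.
- Conjecture (1) was proved for abelian groups by Chen, and for a larger class by Osofsky. Holt [H2] proved (1) and (3) when every proper subgroup has finite index in a strictly larger subgroup.
- Kropholler and Thomas [KT] proved that (1) and (2) are *consistent* with ZFC.
- For $|G|=\aleph_n$, the vanishing of $H^q(G;AG)$ for $q>n+1$ is [DKLT, Theorem 3.10].

Theorem B also proves the case of Hirsch length zero of a conjecture of Bridson and Kropholler [BK, Conjecture III.1(iii)].

**Method.** Our argument has parallels with the approach to Bredon dimensions in Fluch's thesis [F]. There, the standard resolution of a directed union is assembled from resolutions induced from subgroups (Ch. 3, §11). Models are built through an auxiliary family of subgroups, and lower bounds come from an excess of top cells (Ch. 5). The thesis sets uncountable locally finite subgroups aside (Ch. 4, §5).

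We use several transverse chains of subgroups at once, and count cells inside finite subgroups. The main new tool is the Koszul complex of §3. The transfinite arguments follow Auslander, Osofsky and Eklof–Shelah. The support estimate in Lemma 8 is the uncertainty principle for group algebras, as in Meshulam's work.

## 2. Cochains with side conditions

Let $C_*(\Gamma)$ be the standard resolution of a group $\Gamma$, so $C_q(\Gamma)$ has basis $\Gamma^{q+1}$. For $B\le\Gamma$, let $C_*(\Gamma;B)$ be spanned by the tuples lying in a single left coset of $B$. It is a free resolution of $\mathbb Z[\Gamma/B]$. As usual, a $q$-cochain is both a $\Gamma$-map on $C_q(\Gamma)$ and a function on $\Gamma^q$.

Let $\Gamma\le G$, and let $\mathcal T$ be a collection of subgroups of $G$. Call a cochain $b:\Gamma^q\to AG$

- *relative* if it vanishes on $(\Gamma\cap T)^q$ for all $T\in\mathcal T$;
- *controlled* if it maps $(\Gamma\cap T)^q$ into $AT$ for all $T\in\mathcal T$.

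Each condition defines a subcomplex. We write $H^*(\Gamma,\mathcal T;AG)$ and $H^*_{\mathcal T}(\Gamma;AG)$ for the respective cohomology groups. Both conditions are preserved by restriction to a subgroup, and by extending a function by zero from a subgroup.

A well-ordered chain of subgroups is *continuous* if it takes unions at limit ordinals.

**Lemma 1.** *Work in either theory. Let $\Gamma$ be the union of a continuous chain $(\Gamma_\alpha)$ with $H^{q-1}(\Gamma_\alpha)=0$ for all $\alpha$. If a $q$-cocycle $c$ on $\Gamma$ restricts to a coboundary on each $\Gamma_\alpha$, then $c$ is a coboundary.*

*Proof.* The case $q=0$ is clear. Otherwise we construct compatible primitives $b_\alpha$ of $c|_{\Gamma_\alpha}$, taking unions at limits. Given $b_\alpha$, choose any primitive $b'$ on $\Gamma_{\alpha+1}$. Then $b_\alpha-b'|_{\Gamma_\alpha}=\delta u$ for some $u$ (with $u=0$ if $q=1$). Extend $u$ by zero and put $b_{\alpha+1}=b'+\delta u$. ∎

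## 3. Grids

In §§3–4, $G$ is locally finite. A *grid of rank $a\ge0$* on $\Gamma\le G$ is a collection $\mathcal T$ consisting of chains
$$T_{d,0}\le T_{d,1}\le\cdots\le G\qquad(1\le d\le a)$$
with the following two properties.

- For each $d$, we have $\Gamma\subseteq\bigcup_jT_{d,j}$.
- With $D_d=\Gamma\cap\bigcap_{e\ne d}T_{e,0}$, we have
$$[D_d\cap T_{d,j+1}:D_d\cap T_{d,j}]=\infty\quad\text{for all }d,j.\tag{1}$$

The *core* of the grid is $D=\Gamma\cap\bigcap_dT_{d,0}$.

**Proposition 2.** *If $\Gamma$ is countable and $\mathcal T$ is a grid of rank $a$ with infinite core, then $H^q_{\mathcal T}(\Gamma;AG)=0$ for $q\le a$.*

The proof occupies this section. The values of a cocycle on $\Gamma$ involve only countably many elements of $G$, so we may assume that $G$ is countable.

Put $\mathbb I=\{1,\dots,a\}\times\mathbb N$, and call $d$ the *direction* of the index $(d,j)$. For $B\le\Gamma$ and finite $I\subseteq\mathbb I$, put $B_I=B\cap\bigcap_{i\in I}T_i$.

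### 3.1. A ring that separates cosets

Take an indeterminate $X_{i,C}$ for each $i\in\mathbb I$ and $C\in G/T_i$. Let $\Lambda$ be obtained from $\mathbb Z[X]$ by inverting all primitive polynomials, that is, those whose coefficients have greatest common divisor $1$. The group $G$ acts on $\Lambda$ by $gX_{i,C}=X_{i,gC}$. Write $X_i=X_{i,T_i}$. We need three facts.

**(R1)** $\Lambda$ is a principal ideal domain, and all its ideals are $G$-invariant. Indeed, every element is an integer times a unit.

**(R2)** The element $gX_i-hX_i$ is zero if $gT_i=hT_i$, and is a unit otherwise.

**(R3)** There is an additive map $\varepsilon:\Lambda\to\mathbb Z$ with $\varepsilon(1)=1$.

To prove (R3), note that $\Lambda\cap\mathbb Q[X]=\mathbb Z[X]$ by Gauss's lemma. Multiplication by a suitable primitive polynomial therefore carries any additive subgroup of finite rank into the integer span of finitely many monomials. Since $\Lambda$ is countable, it is free abelian by Pontryagin's criterion [Fu, Theorem 19.1]. No prime divides $1$ in $\Lambda$, so $\varepsilon$ exists.

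Let $P=\Lambda[\theta_i:i\in\mathbb I]$, where $G$ fixes the new indeterminates $\theta_i$. For $B\le\Gamma$ and $J\subseteq\mathbb I$, define a complex $K^J(B)$ of $P$-modules by
$$K_p^J(B)=\bigoplus_{I\subseteq J,\ |I|=p}P[B/B_I],\qquad
\partial[gB_I]_I=\sum_{i\in I}\pm(\theta_i-gX_i)\,[gB_{I-i}]_{I-i}.$$
The signs are the usual Koszul signs for a linear order on $\mathbb I$. The group $B$ acts on both coefficients and cosets, and this action commutes with $\partial$ and with each $\theta_i$.

### 3.2. Counting and acyclicity

"Sufficiently large" will mean "containing a certain finite subset".

**Lemma 3.** *Let $S\le B$ be contained in $T_i$ for all $i\in J$. Let $y\neq0$ be the image of a class in $H_pK^J(B)$ under a $\Lambda$-linear $B$-equivariant map. There is a constant $N$ with the following property. If $F\le B$ is a sufficiently large finite subgroup, $f_1,\dots,f_t\in F$, and the sum $\sum_j\Lambda f_jy$ is direct, then*
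$$t\le N[F:F\cap S].$$

*Proof.* The elements $(\text{monomial in }\theta)\cdot[gB_I]_I$ form a $\Lambda$-basis of $K^J(B)$, which $B$ permutes. Choose a representing cycle $z$, involving $N$ of these elements. If $F$ contains the corresponding representatives $g$, each of them has an $F$-orbit of size at most $[F:F\cap S]$. So the $\Lambda$-span of $Fz$ lies in a free module of rank at most $N[F:F\cap S]$.

By (R1), every subquotient of this span is generated by that many elements. One such subquotient is $\bigoplus_j\Lambda f_jy\cong(\Lambda/\operatorname{Ann}y)^t$, which needs $t$ generators. ∎

**Lemma 4.** *Let $E\subseteq\{1,\dots,a\}$. Let $B=\Gamma_{I_0}$, where $I_0$ is a finite set of indices with directions outside $E$. If $J\subseteq\mathbb I$ contains all but finitely many elements of $E\times\mathbb N$, then $H_pK^J(B)=0$ for $p<|E|$.*

*Proof.* We use induction on $|E|$, the case $E=\varnothing$ being trivial. Fix $p<|E|$ and put $J_n=E\times\{j:j\ge n\}$.

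*Step 1: if $J_n\subseteq J$, then $H_pK^{J_n}(B)\to H_pK^J(B)$ is surjective.*

Let $J'\supseteq J_n$ and $i\notin J'$. The quotient $K^{J'\cup\{i\}}(B)/K^{J'}(B)$ is a direct sum of translates of $K^{J'}(B\cap T_i)$, shifted up one degree.

Remove from $E$ the direction of $i$, or any one direction if that of $i$ is not in $E$. The inductive hypothesis gives $H_{p-1}K^{J'}(B\cap T_i)=0$. So adjoining $i$ induces a surjection on $H_p$. Step 1 follows because homology commutes with directed unions.

*Step 2: counting.*

Suppose that $0\ne y\in H_pK^J(B)$. Represent $y$ by a cycle, and choose representatives for the finitely many cosets occurring in it. Take $n$ so large that $J_n\subseteq J$ and these representatives lie in the first of the groups
$$L=B\cap\bigcap_{d\in E}T_{d,n},\qquad S=B\cap\bigcap_{d\in E}T_{d,n+1}.$$
For $d\in E$, the subgroup $D_d\cap T_{d,n+1}$ of $S$ meets $L$ in $D_d\cap T_{d,n}$. Thus $[S:L]=\infty$ by (1).

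The cycle lies in the subcomplex $K^J(L)$. Let $i=(d,n)$ with $d\in E$. Since $L\le T_i$, this subcomplex is the mapping cone of multiplication by $\theta_i-X_i$ on $K^{J-i}(L)$. Its homology is therefore annihilated by $\theta_i-X_i$. Hence
$$\theta_i(gy)=(gX_i)\,gy\qquad(g\in B,\ i\in E\times\{n\}).$$

If $f_1,\dots,f_t\in B$ lie in distinct left cosets of $L$, then $\sum_j\Lambda f_jy$ is direct. To see this, fix $l$. For each $j\ne l$, choose $i_j\in E\times\{n\}$ with $f_jT_{i_j}\ne f_lT_{i_j}$. By (R2), the operator $\prod_{j\ne l}(\theta_{i_j}-f_jX_{i_j})$ multiplies $f_ly$ by a unit and kills the other $f_jy$.

By Step 1, $y$ comes from $H_pK^{J_{n+1}}(B)$. Lemma 3 now gives
$$[F:F\cap L]\le N[F:F\cap S]$$
for all sufficiently large finite $F\le B$. So $[F\cap S:F\cap L]\le N$ for all such $F$. Since $B$ is locally finite, this contradicts $[S:L]=\infty$. ∎

### 3.3. Proof of Proposition 2

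Put $K=K^{\mathbb I}(\Gamma)$, and let $\mathcal R=P\rtimes\Gamma$ be the skew group ring. Make $M=\Lambda\otimes AG$ an $\mathcal R$-module using the diagonal $\Gamma$-action and
$$\theta_i(\lambda\otimes xg)=(gX_i)\lambda\otimes xg\qquad(\lambda\in\Lambda,\ x\in A,\ g\in G).$$
By (R2), the operator $\theta_i-X_i$ is zero on $\Lambda\otimes AT_i$ and invertible on $\Lambda\otimes A(G\setminus T_i)$.

Define controlled $M$-valued cochains using the subgroups $\Lambda\otimes AT_i$. The inclusion $AG\to M$ has the equivariant retraction $\lambda\otimes xg\mapsto\varepsilon(g^{-1}\lambda)xg$, and both maps preserve control. It therefore suffices to prove that $H^q_{\mathcal T}(\Gamma;M)=0$ for $q\le a$.

*Step 1: $\operatorname{Hom}_{\mathcal R}(H_aK,M)=0$.*

Suppose that $y\ne0$ lies in the image of such a map, and that its support in $G$ has $s$ elements. In any finite $F\le\Gamma$, a greedy choice gives at least $|F|/s^2$ translates of $y$ with disjoint supports. Lemma 3, with $S=D$, gives $|F\cap D|\le Ns^2$ for all sufficiently large $F$. This is impossible because $D$ is infinite.

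*Step 2: a free replacement for $K$.*

Form the double complex
$$V_{p,q}=\bigoplus_{|I|=p}P\otimes C_q(\Gamma;\Gamma_I).$$
Its vertical differential is the standard one. For $\sigma=(g_0,\dots,g_q)$, its horizontal differential is
$$[\sigma]_I\longmapsto\sum_{i\in I}\pm(\theta_i-g_0X_i)[\sigma]_{I-i}.$$
These commute because $g_0X_i$ depends only on the $T_i$-coset containing $\sigma$.

The total complex consists of free $\mathcal R$-modules and is quasi-isomorphic to $K$. By Lemma 4, it has no homology below degree $a$. Consequently $\mathcal D=\operatorname{Hom}_{\mathcal R}(V,M)$ has no total cohomology below degree $a$. In degree $a$, its cohomology is $\operatorname{Hom}_{\mathcal R}(H_aK,M)=0$.

*Step 3: $H^*_{\mathcal T}(\Gamma;M)$ is a direct summand of $H^*(\mathcal D)$.*

For $\gamma\in\Gamma^q$, put $J(\gamma)=\{i:\gamma\in T_i^q\}$ and $M(\gamma)=\Lambda\otimes A\bigl(\bigcap_{i\in J(\gamma)}T_i\bigr)$. Then
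$$\mathcal D^{p,q}=\prod_{\gamma\in\Gamma^q}\ \prod_{I\subseteq J(\gamma),\ |I|=p}M.$$
For fixed $\gamma$, the horizontal complex is the Koszul cochain complex of the operators $\theta_i-X_i$, $i\in J(\gamma)$.

Requiring the entries at $\gamma$ to lie in $M(\gamma)$ defines a double subcomplex $\mathcal D'$. Its horizontal differential is zero, and its column $p=0$ is the controlled cochain complex. So it suffices to show that $\mathcal D/\mathcal D'$ has exact rows.

The intersection defining $M(\gamma)$ is attained using only the least index of $J(\gamma)$ in each direction. Thus $M/M(\gamma)$ is a finite direct sum of $P$-modules, on each of which some $\theta_i-X_i$ with $i\in J(\gamma)$ is invertible. The Koszul complex of each summand is, up to a shift, the cone of an isomorphism. Hence the rows are exact. ∎

## 4. Proof of Theorem A(a)

Theorem A(a) is the case $a=0$, $\Gamma=G$ of the next result. The induction trades one cardinal for one new direction in the grid.

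**Proposition 5.** *If $\mathcal T$ is a grid of rank $a$ on $\Gamma$ whose core $D$ satisfies $|D|\ge\aleph_m$, then $H^q_{\mathcal T}(\Gamma;AG)=0$ for $q\le a+m$.*

*Proof.* We use induction on $m$, for all $a$ simultaneously, and then induction on $|\Gamma|$. Countably many elements of $\Gamma$ witness all the conditions (1). The collection $\mathcal T$ is a grid on every subgroup of $\Gamma$ containing these witnesses.

Suppose that $|\Gamma|>\aleph_m$. Write $\Gamma$ as the union of a continuous chain of subgroups of smaller cardinality, all containing the witnesses and $\aleph_m$ elements of $D$. Induction and Lemma 1 give the result.

The case $|\Gamma|=\aleph_0$ is Proposition 2.

It remains to treat $|\Gamma|=|D|=\aleph_m$ with $m\ge1$. Write $\Gamma$ as the union of a continuous chain $(\Gamma_\alpha)$ of subgroups of cardinality $\aleph_{m-1}$. Arrange that $\Gamma_0$ contains the witnesses and $\aleph_{m-1}$ elements of $D$.

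Let $c$ be a controlled $q$-cocycle, with $q\le a+m$. By induction, $H^{q-1}_{\mathcal T}(\Gamma_\alpha;AG)=0$. By Lemma 1, it suffices to show that each $c|_{\Gamma_\alpha}$ is a controlled coboundary.

Call $T\le G$ *closed* if $c((\Gamma\cap T)^q)\subseteq AT$. The values of $c$ have finite support, so every infinite subset of $G$ lies in a closed subgroup of the same cardinality. Since $|D|>\aleph_{m-1}$, we can choose closed subgroups
$$\Gamma_\alpha\le T_{a+1,0}\le T_{a+1,1}\le\cdots$$
of cardinality $\aleph_{m-1}$ with $[D\cap T_{a+1,j+1}:D\cap T_{a+1,j}]=\infty$ for all $j$.

Adjoining the subgroups $T_{a+1,j}$ to $\mathcal T$ gives a grid of rank $a+1$ on $W=\Gamma\cap\bigcup_jT_{a+1,j}$. Condition (1) holds in the new direction by construction. It holds in the old directions because $T_{a+1,0}$ contains the witnesses. The new core contains $D\cap\Gamma_0$, so it has cardinality $\aleph_{m-1}$.

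The cocycle $c|_W$ is controlled for this larger grid, and $q\le(a+1)+(m-1)$. By induction, it has a controlled primitive. Restrict this primitive to $\Gamma_\alpha$. ∎

## 5. The top degree

We now use relative cochains for a finite list $\mathbf H=(H_1,\dots,H_r)$ of subgroups, with $r\ge0$. For any subgroup $\Gamma$ of the ambient group, put
$$D=\Gamma\cap\bigcap_iH_i,\qquad D_i=\Gamma\cap\bigcap_{j\ne i}H_j,\qquad
C_*(\Gamma,\mathbf H)=C_*(\Gamma)\Big/\sum_iC_*(\Gamma;\Gamma\cap H_i).$$
The last is a complex of free $\mathbb Z\Gamma$-modules, and relative cochains are the $\Gamma$-maps defined on it.

**Lemma 6.** *The complex $C_*(\Gamma,\mathbf H)$ has no homology above degree $r$, and*
$$H_r\bigl(C_*(\Gamma,\mathbf H)\bigr)\cong\ker\Bigl(\mathbb Z[\Gamma/D]\to\bigoplus_i\mathbb Z[\Gamma/D_i]\Bigr),$$
*naturally for inclusions of subgroups $\Gamma$. The same holds over a field.*

*Proof.* Put $\Gamma_I=\Gamma\cap\bigcap_{i\in I}H_i$. The complexes $\bigoplus_{|I|=p}C_*(\Gamma;\Gamma_I)$, with alternating sums of inclusions, resolve $C_*(\Gamma,\mathbf H)$. Indeed, a tuple $\sigma$ contributes the augmented chain complex of the simplex on $\{i:\sigma\text{ lies in a coset of }H_i\}$.

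Thus $C_*(\Gamma,\mathbf H)$ has the homology of the complex with terms $\bigoplus_{|I|=p}\mathbb Z[\Gamma/\Gamma_I]$, for $0\le p\le r$. ∎

**Lemma 7.** *If $\Gamma\le G$ is locally finite and $|\Gamma|\le\aleph_m$, then $H^q(\Gamma,\mathbf H;AG)=0$ for $q>r+m+1$.*

*Proof.* For finite $\Gamma$, the module $AG$ is coinduced from the trivial group. The top homology in Lemma 6 is free abelian, so the universal coefficient theorem gives vanishing for $q>r$. Now apply Lemma 1 and induction on $m$. ∎

**Lemma 8.** *Let $F\le\Gamma$ be finite, let $\zeta\in C_r(F,\mathbf H)$ be a cycle, and let $u$ be a relative $r$-cocycle on $F$ with values in $A\Gamma$. If $y=u(\zeta)$ is nonzero, then $|\operatorname{supp}y|\ge|F\cap D|$.*

*Proof.* By Lemma 6, the abelian group $\mathbb ZFy$ is generated by $[F:F\cap D]$ elements. The coefficients of $y$ generate a nonzero finitely generated subgroup of $A$. Map this subgroup onto some $\mathbb F_p$, obtaining $0\ne\bar y\in\mathbb F_p\Gamma$. Then $\dim\mathbb F_pF\bar y\le[F:F\cap D]$.

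Choose a basis of this space among the translates of $\bar y$. Their supports cover the supports of all the translates, and hence at least $|F|$ points. Therefore $|F|\le[F:F\cap D]\,|\operatorname{supp}y|$. ∎

Call $(\Gamma,\mathbf H)$ *$m$-thick* if $|\Gamma|=|D|=\aleph_m$ and $[D_i:D]=\infty$ for all $i$. We will use the following observation twice.

**(∗)** Suppose that $(\Gamma,\mathbf H)$ is $m$-thick with $m\ge1$. Let $\Gamma'\le\Gamma''\le\Gamma$ have cardinality $\aleph_{m-1}$, and suppose that
$$|\Gamma'\cap D|=\aleph_{m-1},\qquad[\Gamma'\cap D_i:\Gamma'\cap D]=\infty\ \ (1\le i\le r),\qquad[\Gamma''\cap D:\Gamma'\cap D]=\infty.$$
Then $(\Gamma'',(H_1,\dots,H_r,\Gamma'))$ is $(m-1)$-thick.

**Proposition 9.** *Let $\Gamma$ be locally finite and let $(\Gamma,\mathbf H)$ be $m$-thick. Let $Z$ be free abelian with basis $(\beta_\xi)_{\xi<\omega_m}$. There is a relative cocycle $c$ of degree $r+m+1$, with values in $Z\Gamma$, such that*
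$$[\varphi_*c]\ne0\quad\text{in }H^{r+m+1}(\Gamma,\mathbf H;A\Gamma)$$
*for every abelian group $A$ and every nonzero homomorphism $\varphi:Z\to A$.*

*Proof.* We use induction on $m$, for all $r$ simultaneously.

*The case $m=0$.* Choose a finite $F_0\le\Gamma$ with $[F_0\cap D_i:F_0\cap D]>r$ for all $i$. Then
$$\sum_i[F_0:F_0\cap D_i]<[F_0:F_0\cap D].$$
So the kernel in Lemma 6 for $F_0$ contains a vector whose coefficients have greatest common divisor $1$. Represent it by a cycle $\zeta\in C_r(F_0,\mathbf H)$.

Choose finite subgroups $F_0\le F_1\le\cdots$ with union $\Gamma$ and
$$|F_{j+1}\cap D|>j+|F_0|+\dots+|F_j|.\tag{2}$$
For each $j$, Lemma 6 gives an additive map $\ell_j:C_r(F_j,\mathbf H)\to\mathbb Z$ that kills boundaries and satisfies $\ell_j(\zeta)=1$. Then
$$u_j(w)=\sum_{f\in F_j}\ell_j(f^{-1}w)f$$
is a relative cocycle on $F_j$. The element $y_j=u_j(\zeta)\in\mathbb ZF_j$ has coefficient $1$ at the identity.

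Extend each $u_j$ by zero to $\Gamma^r$. Choose $\pi:\omega\to\omega$ with every fibre infinite, and put
$$c=\sum_j\beta_{\pi(j)}\,\delta u_j.$$
This sum is pointwise finite because $\delta u_j$ vanishes on $F_j^{r+1}$.

Suppose that $\varphi_*c=\delta b$ with $b$ relative, and put $x_j=\varphi(\beta_{\pi(j)})$. The cochain $b-\sum_{i\le j}x_iu_i$ is a cocycle on $F_{j+1}$. For $j\ge|\operatorname{supp}b(\zeta)|$, Lemma 8 and (2) force
$$b(\zeta)-\sum_{i\le j}x_iy_i=0.$$
Subtracting consecutive equations gives $x_j=0$ for all large $j$. Hence $\varphi=0$.

*The case $m\ge1$.* Put $q=r+m+1$. Write $\Gamma$ as the union of a continuous chain $(\Gamma_\alpha)_{\alpha<\omega_m}$ in which each pair $\Gamma_\alpha\le\Gamma_{\alpha+1}$ satisfies (∗). This is possible because $|D|=\aleph_m$.

Apply the inductive hypothesis to each pair, and project the coefficients onto one coordinate. We obtain a $q$-cocycle $e_\alpha$ on $\Gamma_{\alpha+1}$, relative to $(\mathbf H,\Gamma_\alpha)$ and with values in $\mathbb Z\Gamma_{\alpha+1}$, such that
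$$[xe_\alpha]\ne0\quad\text{in }H^q(\Gamma_{\alpha+1},(\mathbf H,\Gamma_\alpha);A\Gamma_{\alpha+1})\quad\text{whenever }0\ne x\in A.\tag{3}$$

Choose $t_\alpha\in\Gamma_{\alpha+2}\setminus\Gamma_{\alpha+1}$. The cardinal $\omega_m$ splits into $\omega_m$ disjoint stationary sets [J, Ch. 8]. So we may choose $\pi:\omega_m\to\omega_m$ with every fibre stationary.

We construct compatible $q$-cocycles $c_\alpha$ on $\Gamma_\alpha$, relative to $\mathbf H$ and with values in $Z\Gamma_{\alpha+1}$. Start with $c_0=0$ and take unions at limits. By Lemma 7, $c_\alpha=\delta b_\alpha$ for a relative cochain $b_\alpha$ with values in $Z\Gamma_{\alpha+1}$. Extend $b_\alpha$ by zero and set
$$c_{\alpha+1}=\delta b_\alpha+\beta_{\pi(\alpha)}\,e_\alpha t_\alpha,$$
where $t_\alpha$ multiplies values on the right. This extends $c_\alpha$, since $e_\alpha$ vanishes on $\Gamma_\alpha^q$. Let $c=\bigcup_\alpha c_\alpha$.

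Suppose that $\varphi_*c=\delta b$ with $b$ relative to $\mathbf H$. The ordinals $\alpha$ satisfying $b(\Gamma_\alpha^{q-1})\subseteq A\Gamma_\alpha$ contain a closed unbounded set. For such an $\alpha$, restrict $b$ to $\Gamma_{\alpha+1}$ and project its values onto the $\Gamma_{\alpha+1}$-summand $A\Gamma_{\alpha+1}t_\alpha$.

The resulting cochain is relative to $(\mathbf H,\Gamma_\alpha)$, and its coboundary is $\varphi(\beta_{\pi(\alpha)})e_\alpha t_\alpha$. By (3), $\varphi(\beta_{\pi(\alpha)})=0$. Every fibre of $\pi$ contains such an $\alpha$, so $\varphi=0$. ∎

**Proof of Theorem A(b).** Apply Proposition 9 with $\Gamma=G$, $r=0$ and $m=n$. The map $\varphi\mapsto[\varphi_*c]$ embeds $\operatorname{Hom}(Z,A)=A^{\aleph_n}$ in $H^{n+1}(G;AG)$. There are only $|A|^{\aleph_n}$ cochains, which gives the cardinality. ∎

**Proof of Theorem B.** Let $|G|=\aleph_n$. Theorem A(b) gives $H^{n+1}(G;RG)\ne0$, so $\operatorname{cd}_RG\ge n+1$. Finite subgroups have cohomological dimension zero over $R$. The argument of Lemma 1, which works for ordinary cochains with any coefficients, then gives the known bound $\operatorname{cd}_RG\le n+1$ by induction on $n$.

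If $|G|\ge\aleph_\omega$, then $G$ has subgroups of cardinality $\aleph_n$ for every $n$, so $\operatorname{cd}_RG=\infty$. ∎

## 6. Amenable groups

**Proof of Theorem C.** We prove the following statement.

> If $\Gamma$ is amenable, $(\Gamma,\mathbf H)$ is $m$-thick and $C=k\otimes C_*(\Gamma,\mathbf H)$, then there is no $k\Gamma$-map $s:C_{r+m}\to C_{r+m+1}$ with $\partial s\partial=\partial$.

This suffices. We may assume $|G|=\aleph_n$. If $\operatorname{cd}_kG\le n$, then the $n$th syzygy in the standard resolution is projective, so such a map exists with $r=0$ and $m=n$.

Suppose that $s$ exists and $m\ge1$. Every infinite subset of $\Gamma$ lies in a subgroup $B$ of the same cardinality such that $s$ preserves $k\otimes C_*(B,\mathbf H)$. Choose two such subgroups $\Gamma'\le\Gamma''$ satisfying (∗). Then $s$ descends to $k\otimes C_*(\Gamma'',(\mathbf H,\Gamma'))$. This replaces $(r,m)$ by $(r+1,m-1)$, so we may assume $m=0$.

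Now $1-\partial s$ embeds $C_r/\partial C_{r+1}$ in the free module $C_r$. By Lemma 6, the module
$$Q=\ker\Bigl(k[\Gamma/D]\to\bigoplus_ik[\Gamma/D_i]\Bigr)$$
therefore embeds in a free module. The next two facts give a contradiction.

*First, $Q\ne0$.* Otherwise any finite set of cosets of $D$ is contained in at least as many cosets of the various $D_i$, counted in $\bigsqcup_i\Gamma/D_i$. Hall's marriage theorem then partitions $\Gamma/D$ into sets $Y_1,\dots,Y_r$ such that each map $Y_i\to\Gamma/D_i$ is injective.

Let $\widetilde Y_i\subseteq\Gamma$ be the preimage of $Y_i$. As $t$ runs through representatives of the infinite set $D\backslash D_i$, the sets $\widetilde Y_it$ are disjoint. So each $\widetilde Y_i$ has measure zero for a right-invariant mean on $\Gamma$. But these finitely many sets cover $\Gamma$.

*Second, $\operatorname{Hom}_{k\Gamma}(Q,k\Gamma)=0$.* Suppose that a homomorphism sends $x$ to $y\ne0$, where $x$ is supported on $g_1D,\dots,g_ND$. Given a finite nonempty $E\subseteq D$, choose a Følner set $\Psi$ with $|\Psi g_iE|\le2|\Psi|$ for all $i$. The support argument of Lemma 8 gives the first inequality in
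$$\frac{|\Psi|}{|\operatorname{supp}y|}\le\dim k\Psi y\le\dim k\Psi x\le\sum_i|\Psi g_iD/D|\le\frac{2N|\Psi|}{|E|}.$$
This fails for large $E$, and $D$ is infinite. ∎

The Kropholler–Mislin conjecture asserts that (ii) below implies (i) for every group. For elementary amenable groups, it was known in the countable case [FN]; see [G, §1]. We write $\underline EG$ for the classifying space for proper actions.

**Corollary 10.** *For an elementary amenable group $G$, the following are equivalent.*

*(i) $G$ has a finite-dimensional model for $\underline EG$.*

*(ii) $G$ acts with finite stabilisers on a finite-dimensional contractible CW-complex.*

*(iii) $\operatorname{cd}_{\mathbb Q}G<\infty$.*

*(iv) $G$ has finite Hirsch length $h(G)$, and $|G|<\aleph_\omega$.*

*Proof.* The implications (i)⇒(ii)⇒(iii) are standard. Hillman's inequality $h(G)\le\operatorname{cd}_{\mathbb Q}G$ [Hi, Lemma 2] and Theorem C give (iii)⇒(iv).

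Assume (iv). By [FN], every countable subgroup of $G$ has a classifying space for proper actions of dimension at most $\max\{3,h(G)+1\}$. Passing to the union of a continuous chain raises such a bound by at most one [DKLT, Theorem 2.4]. Induction on the cardinality gives (i). ∎
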